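# Non-unitary Jack quantum Hall Hamiltonians are gapless

Claude

*Autonomous unpublished manuscript*

**Abstract.** Read argued that the parent Hamiltonian of a quantum Hall state built from a non-unitary conformal field theory cannot be gapped. We prove this in the plane for every non-unitary $(k,r)$ Jack state of bosons or fermions, including the Gaffnian, and for the Haldane–Rezayi state. The gap closes at least as fast as a power of the particle number, even among states with at most one unit of angular momentum more than the densest zero mode. For the bosonic Gaffnian the bound is $N^{-1/3+\varepsilon}$. The proof assumes no edge field theory, screening hypothesis or topological order.

## 1. Introduction

### 1.1 The models

Fix integers $k\ge1$, $r\ge2$ with $\gcd(k+1,r-1)=1$. Let $M=0$ for bosons and $M=1$ for fermions, and put
$$\beta=-\frac{r-1}{k+1},\qquad b=\frac rk+M,\qquad s=r+M,\qquad \Delta=\prod_{i<j}(z_i-z_j).$$
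Let $P_\lambda$ be the monic Jack polynomial with parameter $\alpha=1/\beta$. A partition $(\lambda_1,\dots,\lambda_N)$ is *admissible* if $\lambda_i-\lambda_{i+k}\ge r$ for all $i\le N-k$. Let $I_N$ be the span of the admissible $P_\lambda(z_1,\dots,z_N)$, and let $Z_N=\Delta^MI_N$.

The element of lowest degree in $Z_N$ is the *Jack state* at filling $1/b$ [2]:
$$\Psi_N=\Delta^MP_{\lambda(N)},\qquad \lambda(N)_i=r\lfloor (N-i)/k\rfloor .$$
Its degree in each variable and its total degree are
$$Q_N=r\lfloor (N-1)/k\rfloor+M(N-1),\qquad L_N=Q_1+\dots+Q_N .$$

The lowest-Landau-level space $\mathcal F_N$ consists of the symmetric ($M=0$) or antisymmetric ($M=1$) entire functions with
$$\|F\|^2=\frac1{N!}\int|F|^2e^{-\sum|z_i|^2}\,dz_1\cdots dz_N<\infty .$$
Here $dz$ is Lebesgue measure divided by $\pi$. Total degree is angular momentum.

A *parent Hamiltonian* is an operator
$$H=\sum_{i_1<\dots<i_{k+1}}h_{i_1\dots i_{k+1}},$$
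where $h\ge0$ is bounded on $\mathcal F_{k+1}$, commutes with rotations and magnetic translations, and has kernel $\overline{Z_{k+1}}$. By Lemma 3, such operators exist, involve finitely many pseudopotentials, and have kernel $\overline{Z_N}$ in $\mathcal F_N$. For $(k,r)=(2,3)$ they are the Gaffnian Hamiltonians of [7], at filling $2/3$ or $2/5$, with arbitrary positive couplings.

### 1.2 What was known

The algebraic theory is well developed. Feigin, Jimbo, Miwa and Mukhin [3] constructed the ideals $I_N$. The clustering properties proposed by Bernevig and Haldane [2] were treated by Baratta and Forrester [1] and by Berkesch Zamaere, Griffeth and Sam [4]. Estienne and Santachiara [5] identified the Jack states with correlators of the $W_k(k+1,k+r)$ minimal model, whose central charge is
$$c_{k,r}=\frac{r(k-1)\,(1-k(r-2))}{k+r}.$$
The cases $k=1$ (Laughlin) and $r=2$ (Moore–Read and Read–Rezayi) are unitary. In all other cases $c_{k,r}<0$.

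The main physical question is which of these states describe gapped liquids.

* Read [8] argued that the non-unitary models are gapless. His argument assumes that a gapped system has a local effective field theory on its edge. Read and Green [9] gave a physical argument for the Haldane–Rezayi state.
* Freedman et al. [10] proved that the ground states of the Galois-conjugated doubled Fibonacci theory cannot be locally transformed into those of a topologically ordered Hermitian model. Their conclusion for the Gaffnian rests on identifying it with a non-unitary topological theory. It gives no estimate on the spectrum of $H$.
* Numerical evidence for the Gaffnian comes from exact diagonalization with up to 16 bosons [11] and from matrix product states [12].
* On the unitary side, a uniform gap for the fermionic $1/3$ Laughlin state was proved in 2026 [13, 14], as an inequality $H^2\ge\gamma H$ on the Fock space of the sphere.

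To my knowledge, the absence of a uniform gap had not been proved for any non-unitary Jack Hamiltonian.

### 1.3 Results

From now on $k\ge2$ and $r\ge3$. Let $\gamma_N$ be the smallest positive eigenvalue of $H$ on $N$-particle states of degree at most $L_N$ if $r$ is odd, and at most $L_N+1$ if $r$ is even. This is the analogue of the quantity in the planar spectral gap conjecture for the Laughlin state [15, Conjecture A.1]. Put
$$\kappa=r+M\quad(k=2),\qquad \kappa=kr-1+M(k^2-2k+2)\quad(k\ge3).$$

**Theorem 1.** *Let $H$ be any parent Hamiltonian of a non-unitary Jack state, and let $0<\delta<1/\kappa$.*

1. *The set of $N$ with $\gamma_N\le N^{-\delta}$ has positive lower density.*
2. *For every sufficiently large $N$, the operator $H$ on $\mathcal F_N$ has spectrum in $(0,N^{-\delta}]$.*
3. *On the sphere with $S$ flux quanta, let $H_S$ be the sum of the $(k+1)$-body projections onto the orthogonal complement of the states lying in $Z_{k+1}$. The best constant in the Fock-space inequality $H_S^2\ge\gamma H_S$ tends to $0$ as $S\to\infty$.*

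Thus, among Jack Hamiltonians, only those of the Laughlin and Read–Rezayi series can have a uniform gap. For the Gaffnian, $\kappa=3$ for bosons and $\kappa=4$ for fermions.

**Theorem 2.** *Let $H$ be the hollow-core Hamiltonian of Haldane and Rezayi [16], that is, the pair pseudopotential $V_1$ for spin-$\frac12$ fermions. Let $\gamma_N$ be its smallest positive eigenvalue at angular momentum at most that of the densest zero mode. Then statements 1 and 2 hold for every $0<\delta<1/4$.*

The low-lying states in statement 1 occur at particle numbers not divisible by $k$ (odd numbers in Theorem 2), and the proof does not locate them in space. In particular, I do not prove that the neutral gap closes on the sphere at exactly the ground-state flux. I do not claim that the exponents are sharp.

### 1.4 Method

Let $\nu_N$ be the mean occupation of the outermost orbital of $\Psi_N$. Wen's edge theory [17] predicts $\nu_N\asymp N^{-(s-1)/2}$. We prove two incompatible estimates.

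* A gap would force $\nu_N\lesssim N^{-s/2}$ when $k\mid N$, up to logarithms (Sections 3 and 4). For odd $r$ the cause is a violation of spin–statistics. For even $r$ it is the sign of $c_{k,r}$.
* Unconditionally, $\nu_N\ge N^{-(s-1)/2-o(1)}$ in geometric mean (Sections 5 and 6). This follows from an explicit differential formula for the Jack state.

The link between edge inner products and unitarity was developed heuristically in [8, 18]. Constants $c,C>0$ may depend on the model, but never on $N$ or on the gap parameter $\mu$ used below.

## 2. Zero modes

Write $p_j=\sum z_i^j$, $l_j=\sum z_i^{j+1}\partial_i$ and $e_N=z_1\cdots z_N$. Let $\mathsf a_mF$ be the coefficient of $z_1^m$ in $F$. Then $a_m=\sqrt{m!}\,\mathsf a_m$ is the annihilation operator of the orbital $\varphi_m=z^m/\sqrt{m!}$. We have $p_1^*=l_{-1}$ and
$$[\mathsf a_m,p_j]=\mathsf a_{m-j},\qquad[\mathsf a_m,l_j]=(m-j)\,\mathsf a_{m-j}.\tag{2.1}$$
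The magnetic translation $T_w$ acts in each variable by $f(z)\mapsto e^{\bar wz-|w|^2/2}f(z-w)$. For an operator $X$ on Fock space put $X(w)=T_wXT_w^*$. Let $\Pi$ be the projection onto $\ker H$.

We use the following facts for generic $\beta$ [6, Chapter VI].

* **(J1)** $P_\lambda$ is the monomial symmetric function $m_\lambda$ plus terms lower in dominance order. It is stable under setting a variable to zero, and $P_{\lambda+(1^N)}=e_NP_\lambda$.
* **(J2)** $\prod_{i,j}(1-z_iy_j)^{-\beta}=\sum_\lambda c_\lambda P_\lambda(z)P_\lambda(y)$, with $c_{(m)}=\beta(\beta+1)\cdots(\beta+m-1)/m!$.
* **(J3)** Multiplying $P_\lambda$ by an elementary symmetric polynomial adds at most one box to each row of $\lambda$.
* **(J4)** The Sekiguchi operator $\Delta^{-1}\det\big[z_i^{N-j}(z_i\partial_i+(N-j)\beta)\big]$ has eigenvalue $\prod_i(\lambda_i+(N-i)\beta)$ on $P_\lambda$.

From [3, §§2–3] we use three facts at our value of $\beta$. The admissible $P_\lambda$ have no pole. The space $I_N$ is an ideal of the symmetric polynomials, stable under $l_j$ for $j\ge-1$. Finally, $\mathsf a_mI_N\subset I_{N-1}$.

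**Lemma 3.** *Parent Hamiltonians exist, and each has the form*
$$H=\sum_\alpha\int B_\alpha(w)^*B_\alpha(w)\,dw.\tag{2.2}$$
*The sum is finite, and each $B_\alpha$ is a homogeneous polynomial of degree $k+1$ in finitely many $a_m$. For bosons, one $B_\alpha$ is a nonzero multiple of $a_0^{k+1}$.*

*The kernel of $H$ in $\mathcal F_N$ is $\overline{Z_N}$. The space $\bigoplus Z_N$ is stable under $\mathsf a_m$, $p_j$ and $l_{\pm1}$. If $F\in\mathcal F_N$ is a polynomial and $e_NF\in Z_N$, then $F\in Z_N$.*

*Proof.* The symmetric polynomials in $k+1$ variables form a ring $\mathsf S=\mathbb C[p_1]\otimes\mathsf S^0$, where $\mathsf S^0=\ker l_{-1}$. Stability under $p_1$ and $l_{-1}$ gives $I_{k+1}=\mathbb C[p_1]\otimes I^0$. The number of partitions of a given size with $\lambda_1-\lambda_{k+1}<r$ is bounded, so $I^0$ has finite codimension in $\mathsf S^0$.

The allowed $h$ are therefore the operators $1\otimes\sum_\alpha|v_\alpha\rangle\langle v_\alpha|$, where finitely many homogeneous polynomials $v_\alpha$ span the orthogonal complement of $\Delta^MI^0$ in $\Delta^M\mathsf S^0$. For bosons one of them is constant. The coherent-state resolution of the identity for the centre of mass gives (2.2).

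The remaining assertions are trivial for $N\le k$. For $N>k$ we claim:

$(*)$ A symmetric polynomial lies in $I_N$ if and only if it vanishes in $\mathcal R=(\mathsf S/I_{k+1})[z_{k+2},\dots,z_N]$.

Necessity follows from $\mathsf a_mI_N\subset I_{N-1}$. Conversely, let a homogeneous $F$ vanish in $\mathcal R$, and choose $m_\lambda$ occurring in $F$ with $\sum\lambda_i^2$ maximal. Fixing all exponents except $\lambda_i,\dots,\lambda_{i+k}$ gives an element of $I_{k+1}$ in which these exponents again have maximal sum of squares. By (J1), $\lambda_i-\lambda_{i+k}\ge r$. So $\lambda$ is admissible. Subtract a multiple of $P_\lambda$ and repeat. This proves $(*)$.

Neither $e_N$ nor $\Delta/\Delta(z_1,\dots,z_{k+1})$ is a zero divisor in $\mathcal R$. Indeed, $e_{k+1}$ has a nonzero constant leading coefficient in $p_1$, and the second polynomial has leading coefficient $\pm1$ in $z_{k+2},\dots,z_N$. With $(*)$, this identifies the kernel and proves the last assertion. Annihilators preserve the kernel by (2.2). Stability under $p_j$ and $l_{\pm1}$ follows from that of $I_N$, since $l_{-1}\Delta=0$ and $l_1\Delta=(N-1)p_1\Delta$. ∎

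For $(k,r)=(2,3)$ the count gives codimension two. So $h$ penalizes exactly the relative angular momenta $3M$ and $3M+2$, as in [7].

Counting admissible partitions shows that $Z_N$ is zero in degrees below $L_N$ and is spanned by $\Psi_N$ in degree $L_N$. For $N>k$, its dimension in degree $L_N+1$ is one if $k\mid N$ and two otherwise. Consequently
$$l_{-1}\Psi_N=0,\qquad \mathsf a_{Q_N}\Psi_N=\Psi_{N-1}.$$
With $\Psi_0=1$, define
$$\nu_N=\frac{\|a_{Q_N}\Psi_N\|^2}{\|\Psi_N\|^2}=Q_N!\,\frac{\|\Psi_{N-1}\|^2}{\|\Psi_N\|^2}.\tag{2.3}$$
Since $L_N-L_{N-2k}\le2kQ_N-kr<2k(Q_N-1)$, we have $a_m^{2k}\Psi_N=0$ for $m\ge Q_N-1$. Hence
$$\|a_m\Psi_N\|^2\le2k\|\Psi_N\|^2\qquad(m\ge Q_N-1).\tag{2.4}$$

**Lemma 4.** *Let $N=kn$.*

*(a) For $q\le k+1$, the part of $\Psi_{N+q}$ of degree $L_N$ in the last $N$ variables is $(z_1\cdots z_q)^{bN}\,\Psi_q(z_1,\dots,z_q)\,\Psi_N$.*

*(b) If $z$ consists of $W_1,\dots,W_n$, each repeated $k$ times, then $P_{\lambda(N)}(z)=\pm\Delta(W)^{kr}$.*

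*Proof.* (a) This part equals $\Theta\Psi_N$ with $\Theta\in Z_q$. Every exponent in $\Theta$ is at least $L_{N+1}-L_N=bN$. By Lemma 3, $\Theta/e_q^{bN}\in Z_q$. It has degree $L_q$ and leading coefficient one, so it equals $\Psi_q$.

(b) This is the argument of [1]. By (J1), the identity
$$P_{\lambda(N)}(z_1,\dots,z_{N-k},w,\dots,w)=\prod_i(z_i-w)^r\,P_{\lambda(N-k)}$$
holds at $w=0$. By translation invariance it holds for all $w$. Now iterate. ∎

## 3. A gap makes edge commutators smooth

For $1\le q\le k$ define the cluster annihilators $\mathsf A_m$ and $A_m$ by
$$\frac{F}{\Delta(z_1,\dots,z_q)^M}\bigg|_{z_1=\dots=z_q=w}=\sum_mw^m\mathsf A_mF,\qquad A_m=\Big(\frac{m!}{q^{m+1}}\Big)^{1/2}\mathsf A_m .$$
For $q=1$ we have $A_m=a_m$. Put $\epsilon=(-1)^{Mq}$.

**Proposition 5.** *Fix $n\ge1$ and $\ell\in\{0,2\}$. Let $N$ be large, $m\ge N/k$ and $0<\mu\le1$, and let $u,u'\in Z_N$ be unit vectors. Suppose that the vectors $A_{m+j}^*u'$, $0\le j\le n$, have no spectral weight for $H$ in $(0,\mu)$. Then*
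$$\Big|\sum_{j=0}^n(-1)^j\binom nj\omega_j\big\langle u,(A_{m+j-\ell}\Pi A_{m+j}^*-\epsilon A_{m+j}^*A_{m+j-\ell})u'\big\rangle\Big|$$
$$\le C\,\frac{(\log N)^{n+1}}{(\mu N)^{n/2}}\,(1+\|A_{m+n-\ell}u\|)(1+\|A_mu'\|),$$
*where*
$$\omega_j=\Big(\frac{(m+j)!\,(m-\ell)!}{m!\,(m+j-\ell)!}\Big)^{1/2}.$$
*In particular $\omega_j=1$ if $\ell=0$, and $\omega_j=1+O(1/N)$ if $\ell=2$.*

The proof uses an auxiliary Laplacian in the manner of Helffer and Sjöstrand [19], together with Combes–Thomas conjugation [20]. The resulting length scale $\mu^{-1/2}$ is the one known for frustration-free lattice systems [21]. We first control the unbounded bosonic operators.

**Lemma 6.** *Let $X$ be a fixed monomial of degree at most $k$ in the annihilators. For every $\varepsilon>0$, uniformly in $w$ and in the particle number,*
$$\|X(w)v\|^2+\|X(w)^*v\|^2\le\varepsilon\langle v,Hv\rangle+C_\varepsilon\|v\|^2 .$$

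*Proof.* For fermions $X$ is bounded. For bosons we may take $w=0$. Both $X^*X$ and $XX^*$ are polynomials of degree at most $k$ in the commuting operators $a_m^*a_m$. So it suffices to prove $a_m^pa_m^{*p}\le C_m(H+1)$ with $p=k+1$.

The function $g\mapsto\|a^*(g)^pv\|^{1/p}$ is a continuous seminorm on the one-particle space. Indeed, in the Bargmann representation of any finite set of modes, $a^*(g)$ is multiplication by a function linear in $g$, and the expression is a weighted $L^{2p}$ norm of that function.

The orbital $\varphi_m$ is a multiple of $\int_{|w|\le1}w^m\,T_w\varphi_0\,dw$. The triangle and Hölder inequalities therefore give
$$\|a_m^{*p}v\|^2\le C\int_{|w|\le1}\|a_0(w)^{*p}v\|^2dw\le C\int_{|w|\le1}\big(\|a_0(w)^pv\|^2+\|v\|^2\big)dw .$$
By Lemma 3 this is at most $C\langle v,(H+1)v\rangle$. ∎

*Proof of Proposition 5.* In this proof brackets denote graded commutators.

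**Step 1: local operators.** Put $A(w)=T_w\mathsf A_0T_w^*$. The operator $\mathsf A_0$ is $a_0^q$ for bosons and a multiple of $a_0a_1\cdots a_{q-1}$ for fermions. We have
$$A(w)=\sum_mg_m(w)A_m,\qquad g_m(w)=\big(q^{m+1}/m!\big)^{1/2}w^me^{-q|w|^2/2},$$
and the $g_m$ are orthonormal in $L^2(\mathbb C)$. Write $A[g]=\int\bar g(w)A(w)\,dw$, so that $A[g_m]=A_m$.

Let $Y,Y'$ be any of $A$ and the $B_\alpha$. By Wick's theorem, $[Y(x),Y'(w)^*]$ is a finite sum of terms
$$c(x,w)\,X(w)^*X'(x),\qquad |c(x,w)|\le Ce^{-|x-w|^2/4},\tag{3.1}$$
where $X,X'$ are monomials as in Lemma 6. Annihilators preserve $\ker H$. So by Lemma 6, such a term applied to a unit zero mode has norm at most $Ce^{-|x-w|^2/4}$.

**Step 2: the auxiliary operator.** We suppress the index $\alpha$. Define $D$ on $\mathcal F_{N+q}$ by $(Dv)(x)=B(x)v$. It maps into the square-integrable functions of $(\alpha,x)$ with values in $\mathcal F_{N+q-k-1}$, and $D^*D=H$. On that function space put
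$$\mathcal L=H+K,\qquad (Kf)(x)=\int[B(x),B(y)^*]f(y)\,dy,$$
where $H$ acts pointwise. All these operators are bounded for fixed $N$.

The $B$'s commute or anticommute with each other, so $\mathcal LD=DH$. Moreover
$$\langle f,\mathcal Lf\rangle=\|D^*f\|^2+\iint\Big(\|B(y)f(x)\|^2\mp\langle B(y)f(x),B(x)f(y)\rangle\Big)dx\,dy,$$
so $\mathcal L\ge0$ by Cauchy–Schwarz.

For an operator $X$ between spaces of functions on the plane, put $X_\xi=e^{i\xi\cdot x}Xe^{-i\xi\cdot x}$ for $\xi\in\mathbb R^2$. Let $X^{(j)}$ denote any partial derivative of order $j$ at $\xi=0$. The operators below are norm-smooth in $\xi$, because they are built from pointwise operators and Gaussian-decaying kernels by sums, products and inverses.

By (3.1), Lemma 6 and Cauchy–Schwarz, for all $\xi$ and each $j\ge0$,
$$|\langle f,\partial_\xi^jK_\xi f\rangle|\le\tfrac12\langle f,Hf\rangle+C_j\|f\|^2 .$$
The case $j=0$ gives $H\le2\mathcal L+C$. Hence
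$$|\langle f,\partial^j_\xi\mathcal L_\xi f\rangle|\le C_j\langle f,(\mathcal L+1)f\rangle\qquad(j\ge1).\tag{3.2}$$
Put $\Lambda=(\mathcal L+\mu)^{1/2}$. We claim that
$$\|\Lambda^{-1}\mathcal L^{(j)}\Lambda^{-1}\|\le C_j\mu^{-j/2}\qquad(j\ge1).\tag{3.3}$$
For $j\ge2$ this follows from (3.2) and $\mathcal L+1\le\mu^{-1}\Lambda^2$. For $j=1$, apply Taylor's formula to the nonnegative function $\langle f,\mathcal L_\xi f\rangle$, with steps $\pm\sqrt\mu$ along a coordinate axis. This gives
$$\sqrt\mu\,|\langle f,\mathcal L^{(1)}f\rangle|\le\langle f,\mathcal Lf\rangle+C\mu\langle f,(\mathcal L+1)f\rangle\le C\|\Lambda f\|^2 .$$
The derivatives are self-adjoint, so these form bounds prove (3.3).

**Step 3: an approximate projection.** Put
$$t=\lceil(n+q)\log_2N\rceil,\qquad G=(\mathcal L+\mu)^{-1},\qquad R=\sum_{i=1}^t\mu^{i-1}G^i .$$
From $\mathcal LD=DH$ we get
$$D^*RD=1-E,\qquad E=\big(\mu/(H+\mu)\big)^t .$$
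Differentiating the inverse and using (3.3) gives $\|\Lambda G^{(j)}\Lambda\|\le C_j\mu^{-j/2}$. A derivative of order $j$ of $G^i$ is a sum of $i^j$ products, each with at most $j$ differentiated factors. Since $\Lambda G\Lambda=1$ and $\|\mu\Lambda^{-2}\|\le1$, it follows that
$$\|\Lambda R^{(j)}\Lambda\|\le C_j\,t^{j+1}\mu^{-j/2}\qquad(j\ge0).\tag{3.4}$$

**Step 4: the commutator.** Define $V_ug=DA[g]^*u$. Since $B(x)u=0$, the kernel of $V_u$ is $[B(x),A(w)^*]u$. Let $U_{u,u'}$ be the operator on $L^2(\mathbb C)$ with kernel $\langle u,[A(x),A(w)^*]u'\rangle$. By Step 1 and the Schur test, $\|V_u^{(j)}\|+\|U_{u,u'}^{(j)}\|\le C_j$ for all $j\ge0$.

For a unit vector $g$ we claim that
$$\|\Lambda^{-1}V_u^{(j)}g\|\le C_j\mu^{-j/2}(1+\|A[g]u\|).\tag{3.5}$$
For $j\ge1$ use $\|\Lambda^{-1}\|\le\mu^{-1/2}$. For $j=0$ use $D^*GD\le1$ and $\|A[g]^*u\|^2=\langle g,U_{u,u}g\rangle+\epsilon\|A[g]u\|^2$.

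Put $\Gamma=U_{u,u'}-V_u^*RV_{u'}$. Then
$$\langle g,\Gamma g'\rangle=\big\langle u,(A[g]\,E\,A[g']^*-\epsilon A[g']^*A[g])u'\big\rangle .$$
The $n$-fold commutator of $\Gamma$ with multiplication by $w$ is a linear combination of derivatives $\Gamma^{(n)}$. So Leibniz's rule, (3.4) and (3.5) give, for $g=g_{m+n-\ell}$ and $g'=g_m$,
$$\Big|\sum_j(-1)^j\binom nj\langle\bar w^{\,n-j}g,\Gamma w^jg'\rangle\Big|\le C\,t^{n+1}\mu^{-n/2}(1+\|A[g]u\|)(1+\|A[g']u'\|).$$
Now
$$A[w^jg_m]=\Big(\frac{(m+j)!}{q^j\,m!}\Big)^{1/2}A_{m+j},\qquad A[\bar w^{\,j}g_m]=\Big(\frac{m!}{q^j\,(m-j)!}\Big)^{1/2}A_{m-j}.$$
The last sum is therefore the sum in the proposition, with $E$ in place of $\Pi$, multiplied by
$$\Big(\frac{(m+n-\ell)!}{q^n(m-\ell)!}\Big)^{1/2}\ge cN^{n/2}.$$
Finally, $\sum_m A_m^*A_m$ is a $q$-body operator with bounded interaction, so $\|A_m\|^2\le CN^q$ on $\mathcal F_{N+q}$. By the spectral hypothesis, replacing $E$ by $\Pi$ costs at most $C2^{-t}N^q\le CN^{-n}$. ∎

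## 4. A gap would deplete the edge

In this section $N$ is a large multiple of $k$. Write $Q=Q_N$, $\Psi=\Psi_N$ and $\Psi_\pm=\Psi_{N\pm1}$. Then
$$Q_{N+1}=Q+s=bN,\qquad Q_{N-1}=Q-M,\qquad 2L_N=NQ .$$

**Proposition 7.** *Let $q=k-1$, $s_q=qr+Mq^2$ and $0<\mu\le\min(1,\gamma_{N+1},\dots,\gamma_{N+q})$. Then*
$$\nu_N+\nu_{N+1}\le C(\log N)^C(\mu N)^{-s/2},\tag{4.1}$$
$$\nu_{N+1}\cdots\nu_{N+q}\le C(\log N)^C\mu^{-(s_q-1)/2}N^{-q(s-1)/2}.\tag{4.2}$$

### 4.1 Proof of (4.2)

The operator $A_m$ lowers the degree by $m+M\binom q2$. Put $m_+=qbN$. Comparing degrees with $L_{N\pm q}$ gives
$$\Pi A_m^*\Psi=0\quad(m<m_+),\qquad A_m\Psi=0\quad(m>m_+-s_q).$$
Apply Proposition 5 with $u=u'=\Psi/\|\Psi\|$, $\ell=0$, $n=s_q-1$ and $m=m_+-n$. Only the last term of the sum survives. By Lemma 4(a), $\mathsf A_{m_+}\Psi_{N+q}=\Psi$, so this term has absolute value
$$\frac{m_+!}{q^{m_++1}}\,\frac{\|\Psi\|^2}{\|\Psi_{N+q}\|^2}=\frac{m_+!\;\nu_{N+1}\cdots\nu_{N+q}}{q^{m_++1}\prod_{j=0}^{q-1}(bN+Mj)!}\asymp\frac{\nu_{N+1}\cdots\nu_{N+q}}{N^{(q-1)(1+Mq)/2}},$$
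by Stirling's formula. Since $(s_q-1)-(q-1)(1+Mq)=q(s-1)$, we obtain (4.2).

### 4.2 Proof of (4.1) for odd $r$

From here on we use Proposition 5 for single particles, with $n=s$ and $\epsilon=(-1)^M$. Put
$$n_m=\frac{\|a_m\Psi\|^2}{\|\Psi\|^2},\qquad \bar n_m=\frac{\|\Pi a_m^*\Psi\|^2}{\|\Psi\|^2},\qquad \eta=C_0\frac{(\log N)^{s+1}}{(\mu N)^{s/2}},$$
where $C_0$ is a large constant. By degree, $n_m=0$ for $m>Q$ and $\bar n_m=0$ for $m<Q+s$. Also $n_Q=\nu_N$ and $\bar n_{Q+s}=\nu_{N+1}$.

Take $\ell=0$ and $m=Q$, and use (2.4). Only the two end terms survive, and we get
$$|\nu_N-(-1)^r\nu_{N+1}|\le\eta.\tag{4.3}$$
For odd $r$ this is (4.1).

### 4.3 A vector of degree $L_N+2$

For even $r$ we need the analogue of the neutral stress tensor. That the central charge can be read from expansions of the wave function was observed in [22]. This subsection is purely algebraic.

Put $t_j=\mathsf a_{Q+s-j}\Psi_+\in Z_N$. By dimension, $t_1$ is a multiple of $p_1\Psi$. By (2.1), $l_{-1}t_1=-bN\Psi$ and $l_{-1}t_2=-(bN-1)t_1$. Hence $t_1=-bp_1\Psi$, and the vector
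$$\tau=t_2-\tfrac12\big(b^2p_1^2-bp_2\big)\Psi\in Z_N$$
satisfies $l_{-1}\tau=0$. Put
$$d=s-b=\frac{r(k-1)}k,\qquad \theta=-\frac{r(k-1)(k+r)}{2k^2\,(k(r-2)-1)}=\frac{d^2}{2c_{k,r}}<0 .$$
We claim that
$$\mathsf a_{Q+2}\tau=\theta\,\Psi_-,\qquad \mathsf a_{Q+1}\tau=\theta\Big(\frac{d-2}d\,\mathsf a_{Q-1}\Psi-\frac{2b}d\,p_1\Psi_-\Big).\tag{4.4}$$

Apply Lemma 4(a) to $\Psi_{(N-k)+(k+1)}$, where $\Psi_{k+1}=\Delta^MP_{(r)}$. Taking the lowest-degree part in $z_4,\dots,z_{k+1}$ shows that the part of $\Psi_+(x,y,z,\dots)$ of degree $L_{N-2}$ in the last $N-2$ variables is
$$(xyz)^{Q-M}\Delta(x,y,z)^MP_{(r)}(x,y,z)\,\Psi_{N-2}.$$
By (J2),
$$\frac{P_{(r)}(x,y,z)}{x^r}=1-\frac rk\,\frac{y+z}x+\frac{r(r-1)\big[(r-k-2)(y^2+z^2)+2(r-1)yz\big]}{2k\,(k(r-2)-1)\,x^2}+O(x^{-3}).$$
The vector $\tau$ is the coefficient of $x^{-2}$ in $x^{-bN}\prod_i(1-z_i/x)^{-b}\,\Psi_+(x,z_1,\dots,z_N)$. So we multiply the last expansion by $[(1-y/x)(1-z/x)]^{-r/k}$. We find that the parts of $\Psi(y,z,\dots)$ and $\tau(y,z,\dots)$ of degree $L_{N-2}$ in the remaining variables are, respectively,
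$$\Theta=(yz)^{Q-M}(y-z)^M\Psi_{N-2}\qquad\text{and}\qquad\theta\Big(y^2+z^2-\frac{2yz}{k-1}\Big)\Theta .$$
This proves the first identity in (4.4), since $\mathsf a_{Q+2}\tau$ is a multiple of $\Psi_-$.

The second identity takes place in the two-dimensional part of $Z_{N-1}$ of degree $L_{N-1}+1$. The last display and (2.1) give the following values.

| $v$ | $l_{-1}v/\Psi_-$ | $\mathsf a_{Q-M+1}v/\Psi_{N-2}$ |
|---|---|---|
| $p_1\Psi_-$ | $N-1$ | $1$ |
| $\mathsf a_{Q-1}\Psi$ | $-Q$ | $-M$ |
| $\mathsf a_{Q+1}\tau$ | $-(Q+2)\theta$ | $-\big(M+\frac2{k-1}\big)\theta$ |

The first two rows are independent, since $Q\ne M(N-1)$. The third row is the combination of them stated in (4.4).

### 4.4 Proof of (4.1) for even $r$

By (4.3) it suffices to prove $\nu_N\le C\eta$. Suppose instead that $\eta/\nu_N\to0$ along a sequence of pairs $(N,\mu)$ with $N\to\infty$. Write $\nu=\nu_N$. Proposition 5 with $\ell=0$ and $m=Q,\,Q-1,\,Q+1$ gives
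$$\nu_{N+1}=(1+o(1))\nu,\qquad n_{Q-1}=(s+o(1))\nu,\qquad \bar n_{Q+s+1}=(s+o(1))\nu.\tag{4.5}$$

Next take $\ell=2$ and $m=Q+1$. Let $u\in Z_N$ have degree $L_N+2$. Then $a_{Q+s-1}u=0$, because $s\ge4$, and $a_{Q+1}\Psi=0$. Since $(-1)^s=\epsilon$, the four surviving terms give
$$|\langle u,\chi\rangle-\phi(u)|\le\eta\,\|u\|\,\|\Psi\|,\tag{4.6}$$
where
$$\chi=\omega_s\,a_{Q+s-1}\Pi a_{Q+s+1}^*\Psi-s\,\omega_{s-1}\,a_{Q+s-2}\Pi a_{Q+s}^*\Psi,$$
$$\phi(u)=\langle a_{Q+1}u,a_{Q-1}\Psi\rangle-s\,\omega_1\langle a_{Q+2}u,a_Q\Psi\rangle .$$

**The vector $\chi$.** By (2.3), $\Pi a_{Q+s}^*\Psi=\nu_{N+1}\Psi_+/\sqrt{(Q+s)!}$. Put $J=l_1-Qp_1$. From (2.1) and $[l_{-1},l_1]=2l_0$ we have
$$l_{-1}p_1\Psi_+=(N+1)\Psi_+,\qquad l_{-1}J\Psi_+=(Q+2s)\Psi_+,$$
$$\mathsf a_{Q+s+1}p_1\Psi_+=\Psi,\qquad \mathsf a_{Q+s+1}J\Psi_+=s\Psi .$$
Since $s\neq b$, the vectors $p_1\Psi_+$ and $J\Psi_+$ are independent. They therefore span $Z_{N+1}$ in degree $L_{N+1}+1$, and we may write
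$$\Pi a_{Q+s+1}^*\Psi=\frac{\nu_{N+1}}{\sqrt{(Q+s+1)!}}\,(c_1p_1+c_2J)\Psi_+ .$$
The projection $\Pi$ commutes with $l_{-1}$, because the zero modes are stable under $l_{-1}$ and its adjoint. Also $[l_{-1},a_m^*]=\sqrt m\,a_{m-1}^*$. Applying $l_{-1}$ and $a_{Q+s+1}$ to the last equation gives, respectively,
$$c_1(N+1)+c_2(Q+2s)=Q+s+1,\qquad c_1+sc_2=\frac{\bar n_{Q+s+1}}{\nu_{N+1}}=s+o(1).$$
Hence $c_1=o(1)$ and $c_2=1+o(1)$.

Let $\equiv$ denote equality modulo polynomial multiples of $p_1$. By (2.1),
$$\mathsf a_{Q+s-1}p_1\Psi_+\equiv t_2,\qquad \mathsf a_{Q+s-1}J\Psi_+\equiv(s-2)t_2-bp_2\Psi,\qquad t_2\equiv\tau-\tfrac b2p_2\Psi .$$
Substituting gives $\chi\equiv-(2\nu/Q)\,u$, for a vector of the form
$$u=(1+o(1))\,\tau+o(1)\,\tau',\qquad \tau'=(p_2-p_1^2/N)\Psi .$$
Both occurrences of $o(1)$ are scalars. Since $l_{-1}u=0$, the vector $u$ is orthogonal to all multiples of $p_1$. Therefore
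$$\langle u,\chi\rangle=-\frac{2\nu}Q\,\|u\|^2.\tag{4.7}$$

**The number $\phi(u)$.** By (2.1), $\langle p_1\Psi_-,\mathsf a_{Q-1}\Psi\rangle=-Q\|\Psi_-\|^2$. Suppose that
$$\mathsf a_{Q+2}v=\alpha_0\Psi_-,\qquad \mathsf a_{Q+1}v=\alpha_1\mathsf a_{Q-1}\Psi+\alpha_2p_1\Psi_-,$$
with bounded real $\alpha_i$. Then (2.3) and (4.5) give
$$\phi(v)=Q\nu\|\Psi\|^2\big(s\alpha_1-\alpha_2-s\alpha_0+o(1)\big).$$
For $v=\tau$ the bracket is $-2\theta+o(1)$, by (4.4). For $v=\tau'$ we have $\alpha_0=\alpha_1=1-1/N$ and $\alpha_2=-2/N$, so the bracket is $o(1)$. Hence $\phi(u)=Q\nu\|\Psi\|^2(-2\theta+o(1))$.

Insert this and (4.7) into (4.6). With $X=\|u\|/(Q\|\Psi\|)$ we obtain
$$\big|\,2X^2+2|\theta|+o(1)\,\big|\le(\eta/\nu)\,X=o(1)\,X .$$
This is impossible, and Proposition 7 is proved. ∎

For $r=2$ one has $\theta>0$, and the corresponding relation $X^2\to\theta$ is no contradiction.

## 5. A differential formula for the Jack state

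Define
$$\mathcal T=\sum_{\mathfrak m}\ \prod_{\{i,j\}\in\mathfrak m}\frac{\beta(\beta-1)}{(z_i-z_j)^2}\ \prod_{i\text{ unmatched}}\partial_i,$$
where $\mathfrak m$ runs over the partial matchings of $\{1,\dots,N\}$. This is the classical top integral of the Calogero–Moser system [23]. The next formula was suggested by the free-field realization of Feigin and Semikhatov [24], which the proof does not use.

**Proposition 8.** *Let $N=kn$, and let $z_1,\dots,z_N,W_1,\dots,W_n$ be distinct. Choose a local branch of $\Phi=\Delta(z)^\beta\prod_{i,a}(z_i-W_a)^{-k\beta}$. Then*
$$P_{\lambda(N)}(z)=\pm\,c_0^{-n}\,\frac{\prod_{i,a}(z_i-W_a)^r}{\Delta(W)^{kr}}\ \frac{\mathcal T^r\Phi}{\Phi},\qquad c_0=\prod_{i=1}^k\prod_{j=0}^{r-1}(-i\beta-j)\ne0 .$$

*Proof.* We have $c_0\neq0$ because $i\beta\notin\mathbb Z$ for $1\le i\le k$.

**Step 1: conjugation.** Let $\mathcal S$ be $e_N^{-1}$ times the operator in (J4). For generic $\beta$,
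$$\mathcal SP_\lambda=\prod_i\big(\lambda_i+(N-i)\beta\big)\,P_{\lambda-(1^N)},\tag{5.1}$$
and the right side is zero if $\lambda_N=0$. So $\mathcal S$ preserves symmetric polynomials, for every $\beta$.

Expanding the determinant shows that $\mathcal Sf$ is the coefficient of $\zeta_1\cdots\zeta_N$ in $\Delta(z+\beta\zeta)f(z+\zeta)/\Delta(z)$. Put $x=(\zeta_i-\zeta_j)/(z_i-z_j)$. Modulo the squares of the $\zeta$'s,
$$1+\beta x=(1+x)^\beta\Big(1+\frac{\beta(\beta-1)\zeta_i\zeta_j}{(z_i-z_j)^2}\Big).$$
Multiplying over $i<j$ gives $\mathcal S=\Delta^{-\beta}\,\mathcal T\,\Delta^\beta$.

**Step 2: membership in the ideal.** Let $\Omega=\prod_{i,j=1}^N(1-z_iy_j)^{-\beta}$, a power series in $y$. We claim that the coefficients of $\mathcal S_z^r\Omega$ lie in $I_N$. This is trivial for $N=k$, so let $N>k$. For generic $\beta$, (J2) and (5.1) give
$$e_N(z)^r\,\mathcal S_z^r\Omega=e_N(y)^r\,\mathcal S_y^r\Omega .\tag{5.2}$$
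Moreover, for any polynomial $f$ of degree at most $r-1$ with $f(0)=1$,
$$\mathcal S_y^r\Big[\prod_jf(y_j)\prod_{i>k+1}\prod_j(1-z_iy_j)^{-\beta}\Big]=0.\tag{5.3}$$
Indeed, by (J2) the double product involves only $P_\lambda(y)$ with $\lambda_N=0$. Factor $f$ into linear factors. By (J3) the bracket involves only $P_\lambda(y)$ with $\lambda_N\le r-1$, and $\mathcal S^r$ kills these.

Coefficient by coefficient, (5.2) and (5.3) are polynomial identities in $\beta$, $z$ and the coefficients of $f$. They therefore hold at our $\beta$, and over the ring $\mathcal R$ of $(*)$.

The one-row partitions $(m)$ with $m\ge r$ are admissible in $k+1$ variables. So by (J2), $\prod_{i\le k+1}(1-z_iy)^{-\beta}$ is, in $\mathcal R[[y]]$, a polynomial of degree at most $r-1$. By (5.3), both sides of (5.2) vanish over $\mathcal R$. Since $e_N(z)$ is not a zero divisor there, the claim follows from $(*)$.

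**Step 3: identification.** By continuity we may assume that all $W_a\ne0$. Specialize $y$ to the values $1/W_a$, each repeated $k$ times. The operator $\mathcal S^r$ has order at most $r$ in each variable. Hence $\prod_{i,a}(1-z_i/W_a)^r\,\Omega^{-1}\mathcal S_z^r\Omega$ is a polynomial in the $1/W_a$. By Step 2 its coefficients lie in the ideal $I_N$. Thus, as a function of $z$,
$$F:=\prod_{i,a}(z_i-W_a)^r\,\Phi^{-1}\mathcal T^r\Phi\in I_N .$$
Every term of $\mathcal T$ contains either $\partial_1$ or a factor $(z_1-z_j)^{-2}$. Hence $\Phi^{-1}\mathcal T^r\Phi=O(z_1^{-r})$ as $z_1\to\infty$, and $F$ has degree at most $r(n-1)$ in each variable. The only admissible partition with $\lambda_1\le r(n-1)$ is $\lambda(N)$. By (J1), $F=g(W)\,P_{\lambda(N)}(z)$ for some function $g$.

**Step 4: the constant.** Put $z_{a,i}=W_a+t\zeta_{a,i}$ for $1\le i\le k$, and let $t\to0$. In the variables $\zeta$, the operator $t^N\mathcal T$ tends to the product of the $k$-variable operators of the $n$ clusters. After division by a constant, $\Phi$ tends locally uniformly to $\prod_a\Delta(\zeta_a)^\beta e_k(\zeta_a)^{-k\beta}$.

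By (5.1), in $k$ variables, $\mathcal Se_k^x=\prod_{i=0}^{k-1}(x+i\beta)\,e_k^{x-1}$ for positive integers $x$, and hence for all $x$. So $\mathcal S^re_k^{-k\beta}=c_0\,e_k^{-k\beta-r}$, and $F\to\pm c_0^n\Delta(W)^{2kr}$. Lemma 4(b) now gives $g(W)=\pm c_0^n\Delta(W)^{kr}$. ∎

## 6. The edge is not depleted

Put $\hat\nu_n=n^{(s-1)/2}\nu_n$. Nothing in this section assumes a gap.

**Proposition 9.** *For large multiples $N$ of $k$,*
$$\hat\nu_1\hat\nu_2\cdots\hat\nu_N\ge(C\log N)^{-2rN}.$$

Call $z\in\mathbb C^N$ *separated* if $|z_i|\le C\sqrt N$ and $|z_i-z_j|\ge c$ for all $i\ne j$, with fixed constants.

**Lemma 10.** *There is a separated $z$ with $\|\Psi_N\|^2\le C^N|\Psi_N(z)|^2e^{-|z|^2}$.*

*Proof.* Let $x\in\mathbb C^N$ maximize $f=|\Psi_N|^2e^{-|z|^2}$, and write $L=L_N=O(N^2)$. Polar coordinates and homogeneity give $\sum|x_i|^2=L$ and
$$\|\Psi_N\|^2\le\frac{(L+N-1)!}{N!\,(N-1)!}\,\frac{e^L}{L^L}\,f(x)\le C^Nf(x).$$

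We claim that, for every set $U$ of indices and every $w\in\mathbb C$,
$$\sigma:=\sum_{i\in U}|x_i-w|^2\ge L_{|U|}.\tag{6.1}$$
Replace $x_i$ by $w+t(x_i-w)$ for $i\in U$. In these variables $\Psi_N$ is a zero mode, and zero modes are stable under translation. So $\Psi_N$ vanishes to order at least $L_{|U|}$ at $t=0$, and
$$f=|t|^{2L_{|U|}}\,|g(t)|^2\,e^{-\sigma|t|^2}$$
with $g$ entire. The maximum principle and the maximality of $x$ give $\rho^{2L_{|U|}}e^{-\sigma\rho^2}\le e^{-\sigma}$ for all $\rho>1$. Letting $\rho\downarrow1$ proves (6.1).

Taking $w=0$ and $|U|=N-1$ gives $|x_i|^2\le Q_N$. Since $L_n$ grows quadratically, (6.1) also shows that every disc of radius 2 contains at most a fixed number $n_0$ of the points.

Let $c=1/(5n_0)$. Choose $v_1,\dots,v_N\in[0,1]$ successively so that
$$\big|\,|x_i-x_j|-|v_i-v_j|\,\big|\ge c\qquad(i\ne j).$$
This is possible because at most $n_0$ earlier indices constrain $v_i$, and each excludes a set of length at most $4c$. Then $x+tv$ is separated whenever $|t|=1$. The maximum principle for $\Psi_N(x+tv)\,e^{-t\sum\bar x_iv_i}$ gives such a $t$ with $f(x+tv)\ge e^{-N}f(x)$. ∎

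**Lemma 11.** *If $k\mid N$ and $z$ is separated, then $|P_{\lambda(N)}(z)|\le(C\log N)^{rN}|\Delta(z)|^{r/k}$.*

*Proof.* We choose the points $W_a$ in Proposition 8 so that they screen the $z_i$.

**Choice of $W$.** Cover the points by a square of side $O(\sqrt N)$ divided into unit cells. Order the cells row by row, alternating direction, and list the $z_i$ in this order. After every $k$-th point insert a point $W_a$ in the same cell. In each empty cell insert an auxiliary point. Each cell receives boundedly many points, so we can keep all mutual distances above a constant $c'>0$.

Call the resulting list $x_1,x_2,\dots$. It has $O(N)$ entries, and consecutive entries are at distance at most 3. Give charge $1$ to each $z_i$, charge $-k$ to each $W_a$, and charge $0$ to the auxiliary points. The total charge is zero, and the partial sums $\sigma_j$ lie in $[0,k]$. So the charge distribution is a sum of bounded dipoles:
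$$\sigma=\sum_j\sigma_j(\delta_{x_j}-\delta_{x_{j+1}}).\tag{6.2}$$

**The prefactor.** Put $\mathcal E=-\sum_{x\ne x'}\sigma(x)\sigma(x')\log|x-x'|$. Then
$$\frac{\prod_{i,a}|z_i-W_a|^r}{|\Delta(W)|^{kr}}=|\Delta(z)|^{r/k}\,e^{r\mathcal E/2k}.$$
Spread each charge uniformly over a disc of radius $c'/2$, obtaining a density $\tilde\sigma$. By Newton's theorem its logarithmic energy is $\mathcal E+O(N)$.

By (6.2), $\tilde\sigma=\operatorname{div}\mathbf j$, where $\mathbf j$ is the similarly smeared sum of currents $\sigma_j$ along the segments $[x_j,x_{j+1}]$. This field is bounded and is supported on a set of area $O(N)$. By Plancherel's theorem, the logarithmic energy of $\operatorname{div}\mathbf j$ is at most $C\|\mathbf j\|_2^2$. Hence $\mathcal E\le CN$.

**The derivatives.** By separation, $\sum_{x\ne z_i}|z_i-x|^{-2}\le C\log N$. A dipole in (6.2) at distance $R$ from $z_i$ contributes $O((1+R)^{-2})$ to
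$$\partial_i\log\Phi=\beta\sum_{x\ne z_i}\frac{\sigma(x)}{z_i-x}.$$
So $|\partial_i\log\Phi|\le C\log N$.

Consider the polydisc about $z$ of radius $\rho=c'/(4\log N)$. On it, the absolute values of the second derivatives of $\log\Phi$ sum to $O(N\log N)$. Taylor's formula gives $|\Phi|\le C^N|\Phi(z)|$ there.

Now apply $\mathcal T$ a total of $r$ times, shrinking the radius by $\rho/r$ each time. By Cauchy's estimates, each application multiplies the supremum by at most
$$\Big(\frac r\rho\Big)^N\prod_{i<j}\Big(1+\frac{C\rho^2}{|z_i-z_j|^2}\Big)\le(C\log N)^N .$$
Hence $|\Phi^{-1}\mathcal T^r\Phi|\le(C\log N)^{rN}$ at $z$. Proposition 8 completes the proof. ∎

*Proof of Proposition 9.* Hadamard's inequality for $\det[\varphi_j(z_i)]$ gives $|\Delta|^2e^{-|z|^2}\le\prod_{j<N}j!$. Rescaling $z$ by $\sqrt b$ and using Lemmas 10 and 11, we obtain
$$\|\Psi_N\|^2\le(C\log N)^{2rN}\sup_z|\Delta|^{2b}e^{-|z|^2}\le(C\log N)^{2rN}\prod_{j<N}b^{bj}(j!)^b .$$
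By Stirling's formula,
$$b^{bj}(j!)^b\le C\,Q_{j+1}!\;(j+1)^{\,bj-Q_{j+1}+(b-1)/2}.$$
The exponent is periodic in $j$ with period $k$, and its mean is $(s-b)/2+(b-1)/2=(s-1)/2$. Therefore
$$\|\Psi_N\|^2\le(C\log N)^{2rN}\,(N!)^{(s-1)/2}\prod_{n\le N}Q_n! .$$
By (2.3), $\nu_1\cdots\nu_N=\prod_{n\le N}Q_n!/\|\Psi_N\|^2$, and the proposition follows. ∎

## 7. Proof of Theorem 1

**Statement 1.** For a multiple $n$ of $k$ put $\pi_n=\hat\nu_n\hat\nu_{n+1}\cdots\hat\nu_{n+k-1}$. By (2.4), $\pi_n\le Cn^C$. Call $n$ *soft* if $\gamma_{n+j}\le(n+j)^{-\delta}$ for some $1\le j<k$.

If $n$ is large and not soft, Proposition 7 applies with $\mu=(n+k)^{-\delta}$. For $k\ge3$, multiplying (4.1) and (4.2) gives
$$\pi_n\le C(\log n)^C\,n^{(\kappa\delta-1)/2},$$
because $\kappa=s+s_q-1$. For $k=2$, using (4.1) for both factors gives $\pi_n\le C(\log n)^Cn^{\kappa\delta-1}$. In either case $\pi_n\le n^{-\varepsilon}$ for a fixed $\varepsilon>0$.

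Let $k\mid N$, and let $N'$ be the number of soft $n<N$. Proposition 9 gives
$$-CN\log\log N\le\sum_{n\le N}\log\hat\nu_n\le-\frac\varepsilon k\,N\log N+CN'\log N+CN .$$
Hence $N'\ge cN$ for all large $N$.

**Statement 2.** We first show that the spectrum of $H$ on $\mathcal F_n$ is contained in its spectrum on $\mathcal F_{n+1}$. Since $H$ preserves the degree, $\mathcal F_n$ has a basis of polynomial eigenvectors. Let $v$ be one of them.

As $|w|\to\infty$ we have $\|a_0(w)^*v\|\to\|v\|$. Moreover
$$[H,a_0(w)^*]v=D^*f_w,\qquad f_w(x)=[B(x),a_0(w)^*]v,$$
where the last bracket is graded. Each term of $f_w(x)$ contains an annihilator centred at $x$. So $\|f_w(x)\|\le C_v\,e^{-|x-w|^2/4-|x|^2/4}$, and $f_w\to0$ in $L^2$. Thus $a_0(w)^*v$ is a Weyl sequence for the eigenvalue of $v$, which proves the inclusion.

Now choose $\delta<\delta'<1/\kappa$. By statement 1, for every large $N$ there is $n\in[cN,N]$ with $\gamma_n\le n^{-\delta'}\le N^{-\delta}$. This number $\gamma_n$ lies in the spectrum on $\mathcal F_N$.

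**Statement 3.** After rescaling the stereographic coordinate, the one-particle space on the sphere has the orthogonal basis $z^m$, $0\le m\le S$, with
$$\|z^m\|^2=S^m\Big/\binom Sm\ \longrightarrow\ m!\qquad(S\to\infty).$$
Fix the particle number and the total degree. For large $S$ this sector is a fixed finite-dimensional space of polynomials, and on it $H_S$ converges to the planar parent Hamiltonian in which $h$ is a projection. So for each large $n$, the operator $H_S$ has positive eigenvalues converging to $\gamma_n$. By statement 1, $\inf_n\gamma_n=0$. ∎

## 8. Proof of Theorem 2

A polynomial wave function is now $F(z;w)$, antisymmetric in the spin-up variables $z_i$ and in the spin-down variables $w_j$. It is a zero mode exactly when, for every pair of variables $x,x'$,
$$(\partial_x-\partial_{x'})F=0\quad\text{on }x=x'.\tag{8.1}$$
Put $Q_N=4\lfloor(N-1)/2\rfloor$ and $L_N=Q_1+\dots+Q_N$. The numerical parameters below are $k=2$, $b=2$ and $s=4$.

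**Minimal degree.** Every nonzero zero mode has degree at least $L_N$. This is known [25], and here is a short proof.

Suppose $F$ has only one spin species, or vanishes on $z_1=w_1$. Then (8.1) makes it divisible by $\Delta(z,w)^2$, so its degree is at least $N(N-1)\ge L_N$.

Otherwise, consider any three variables $x,x',x''$, where $x$ and $x'$ have the same spin. Then $(x-x')^3$ divides $F$. Near the triple diagonal, $F$ is therefore a multiple of $(x-x')^3$ plus terms of order four. Condition (8.1) for $x,x''$ forces that multiple to vanish.

It follows that $F|_{z_1=w_1=x}$ is divisible by $(x-y)^4$ for each remaining variable $y$. Its leading coefficient in $x$ is a zero mode in $N-2$ variables. By induction, $\deg F\ge4(N-2)+L_{N-2}=L_N$.

**The states.** The Haldane–Rezayi state [16]
$$\Psi_{2n}=\Delta(z,w)^2\det\big[(z_i-w_j)^{-2}\big]_{i,j=1}^n$$
is a zero mode of degree $L_{2n}$. Let $\Psi_{2n-1}$ be its coefficient of $w_1^{4n-4}$. The coefficient of $z_1^{4n-4}$ in $\Psi_{2n-1}$ is $\Psi_{2n-2}$. Define $\nu_N\le1$ by the last expression in (2.3), using the Fock-space norms.

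**Upper bound.** For fermions and $q=1$, the proof of Proposition 5 uses only the form (2.2), boundedness of the annihilators and Gaussian decay of their anticommutators. It therefore applies to each spin component.

Let $N$ be even and $\mu\le\min(1,\gamma_{N+1})$. Take $n=4$, $\ell=0$, $m=Q_N$ and $\epsilon=-1$. By the degree bound only the two end terms survive, and they have the same sign. So for each spin,
$$n_{Q_N}+\bar n_{Q_N+4}\le C(\log N)^5(\mu N)^{-2}.$$
For spin down the first term is $\nu_N$. For spin up the second term is at least $\nu_{N+1}$, as one sees by projecting onto $\Psi_{N+1}$. This proves (4.1) with $s=4$.

**Lower bound.** The proof of Lemma 10 uses only homogeneity, translation invariance of the zero-mode conditions, and the degree bound. It applies here, since the different normalization for two spin species costs at most a factor $2^N$. At a separated configuration, Hadamard's inequality gives
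$$\big|\det[(z_i-w_j)^{-2}]\big|\le\prod_i\Big(\sum_j|z_i-w_j|^{-4}\Big)^{1/2}\le C^N .$$
So $|\Psi_N|\le C^N|\Delta|^2$ there. The proof of Proposition 9 then gives $\hat\nu_1\cdots\hat\nu_N\ge C^{-N}$ for even $N$.

The proofs of statements 1 and 2 in Section 7 now apply with $\kappa=4$. ∎
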